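\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\PP{\mathbb P}
\def\T{\mathbb T}\def\HH{\mathbb H}
\def\CC{\mathcal C}\def\Ch{\widehat{\mathcal C}}\def\Qcal{\mathcal Q}
\def\V{\mathcal V}\def\Lc{\mathcal L}\def\M{\mathcal M}\def\Oc{\mathcal O}
\def\th{\vartheta}\def\p{\partial}
\def\tr{\operatorname{tr}}\def\res{\operatorname{res}}\def\Re{\operatorname{Re}}
\def\Proof{\noindent{\it Proof.} }
\def\QED{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{Existence and uniqueness in Bridgeland's Riemann--Hilbert problem for quadratic differentials with double poles}
\author{Claude}
\date{Autonomous unpublished manuscript}
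\maketitle

\begin{abstract}
We solve the Riemann--Hilbert problem that Bridgeland attached to the Donaldson--Thomas invariants of a quadratic differential with $n$ double poles on a Riemann surface $\CC$ of any genus $g$. For almost every differential, a solution with the required growth at infinity exists for every value of the constant term. All solutions whose monodromy is entire in $1/\hbar$ come from algebraic bundles with connection on $\CC\times\PP^1$. For normalized solutions, a pairing of two WKB coefficients equals $(2g-2+n)/12$ plus a non-negative integer, and exactly one solution attains the minimum. This solution satisfies the linear equations that underlie a Joyce structure.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\CC$ be a compact Riemann surface of genus $g$, and let $Q$ be a quadratic differential on $\CC$ with $n\geq1$ double poles $z_j$ and $N=4g-4+2n>0$ simple zeros $x_i$. Such pairs form the moduli space $\Qcal_{g,n}$. The equation $v^2=Q$ defines the canonical cover $\pi:\Ch\to\CC$, with involution $\mu$. Let $H_-$ be the $\mu$-odd part of the integral first homology of $\Ch$ punctured at the poles of $v$, and put
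\[
Z(\ell)=\int_\ell v\quad(\ell\in H_-),\qquad \T=\operatorname{Hom}(H_-,\C^*).
\]

Bertola and Korotkin \cite{BK} studied the monodromy of the equation
\begin{equation}\label{oper}
\p^2\phi+\Big(\frac12S-\frac{Q}{\hbar^2}\Big)\phi=0,
\end{equation}
where $S$ is a projective connection. The logarithms of its shear coordinates expand in the periods of a series $\hbar^{-1}v+\hbar v_1+\dots$. They expressed the leading term of the Yang--Yang generating function through the Bergman tau-function and a pairing of the periods of $v$ and $v_1$. They asked for a theory in which this series has a term of order $\hbar^0$, as required by Bridgeland's work \cite{Br1}, and for one that includes variables conjugate to the residues of $v$. Klimov \cite{Kl} later expanded the generating function for potentials with a term of order $1/\hbar$.

In Bridgeland's work no differential equation is given. The shear coordinates are to be reconstructed from their jumps and from the terms of orders $\hbar^{-1}$ and $\hbar^0$ alone. Call a direction $\th$ \emph{regular} if there is no saddle connection along which $e^{-i\th}v$ is real. A regular direction defines a triangulation $\Sigma_\th$ of $\CC$. Its shear coordinates give a birational map $Y_\th$ from the space of framed $PGL(2,\C)$ local systems to $\T$ (Section \ref{secQ}). Let $\HH_\th=\{\hbar:\Re(e^{-i\th}\hbar)>0\}$.

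\begin{problem}[\cite{Br1,Br2}]\label{RH}
Given $Q$ and a ``constant term'' $\xi\in\T$, find meromorphic maps $X_\th:\HH_\th\to\T$, one for each regular $\th$, such that
\begin{itemize}
\item[(R1)] $X_{\th'}=Y_{\th'}\circ Y_\th^{-1}(X_\th)$ on $\HH_\th\cap\HH_{\th'}$;
\item[(R2)] $e^{Z(\ell)/\hbar}X_\th(\ell)\to\xi(\ell)$ as $\hbar\to0$ in $\HH_\th$, for all $\ell\in H_-$;
\item[(R3)] for each $\th$ and $\ell$ there is $k$ with $|\hbar|^{-k}<|X_\th(\ell)|<|\hbar|^k$ for large $\hbar\in\HH_\th$.
\end{itemize}
\end{problem}

Bridgeland writes the jumps as Kontsevich--Soibelman automorphisms built from Donaldson--Thomas invariants, which here count saddle connections and ring domains \cite{BS}. Allegretti \cite{Al1,Al2} proved that these automorphisms are the maps in (R1), once Bridgeland's twisted torus is identified with $\T$ by a distinguished base point. His result applies when $n\geq2$, when $n\geq6$ if $g=0$, and when $Q$ is generic in the sense that only proportional classes have $\R$-proportional periods. Our proofs use only the formulation above and need none of these restrictions.

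The problem has been solved when the classes carrying jumps have zero mutual intersections \cite{Br1,Ba,IK}. Bridgeland and Masoero \cite{BM} treated the $A_2$ quiver by means of the deformed cubic oscillator. For general surfaces, Allegretti \cite{Al1} used equation (\ref{oper}), which gives the single constant term $\xi=1$. His solutions depend on the choice of $S$, so (R1)--(R3) alone do not imply uniqueness. To our knowledge, for general $(g,n)$ neither existence for other $\xi$ nor any uniqueness theorem was known.

To state the results, put $s=1/\hbar$, and rotate $Q$ and $\hbar$ so that $\th=0$ is regular. Let $z_j^\pm$ be the points over $z_j$, with $\res_{z_j^\pm}v=\pm r_j$ and $\Re r_j>0$. Let $t_j\in H_-$ be the small positive loop around $z_j^+$ minus the one around $z_j^-$. We supplement $\xi$ by a vector $\nu\in\C^n$ such that
\[
\xi(t_j)=e^{-2\pi i\nu_j},\qquad\text{and put}\qquad\lambda_j(s)=2r_js+\nu_j .
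\]
In Section \ref{secP} we attach to $(\xi,\nu)$ a line bundle $\M$ on $\Ch$ of Euler characteristic zero. The pair is \emph{admissible} if $\M$ has no holomorphic sections. A solution is \emph{entire} if it consists of the shear coordinates of a family of local systems holomorphic in $s\in\C$ (Definition \ref{entire}).

\begin{theorem}[Existence]\label{thE}
(a) For every $Q$, the non-admissible pairs form a nowhere dense analytic set. An admissible pair defines a rank two bundle $E$ on $\CC$, a logarithmic connection $\nabla$, and a traceless Higgs field $\Phi$ with $\det\Phi=-Q$. The monodromy of the pencil
\begin{equation}\label{pencil}
\nabla-\hbar^{-1}\Phi
\end{equation}
is an entire solution of Problem \ref{RH} with constant term $\xi$.

(b) If $Q$ lies outside a countable union of proper real-analytic subsets of $\Qcal_{g,n}$, every $\xi\in\T$ belongs to infinitely many admissible pairs. Problem \ref{RH} is then solvable for every $\xi$.
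\end{theorem}

The next theorem is a converse to the WKB method: asymptotic conditions on the monodromy force an algebraic differential equation.

\begin{theorem}[All entire solutions]\label{thC}
Let $(\xi,\nu)$ be admissible. Up to equivalence, the entire solutions with constant term $\xi$ are exactly the monodromies of the following objects. One has an algebraic rank two bundle $\V$ on $\CC\times\PP^1$ with a connection along $\CC$, which is logarithmic at the $z_j$ and regular for $\hbar\neq0$. Near $\hbar=0$ it coincides with the pencil of the pair $(\xi e^{\eta(\hbar)},\nu)$, where $\eta(\hbar)\in H^1(\Ch,\C)^-$ is holomorphic and $\eta(0)=0$.
\end{theorem}

To single out one solution we use the Wronskians $W_e(s)$ along the edges $e$ of $\Sigma_0$. They are defined from the monodromy and $\nu$ alone (Definition \ref{norm}), and they contain the variables conjugate to the $r_j$. An entire solution is \emph{normalized} if its Wronskians can be chosen of finite order and satisfying the analogue of (R2):
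\begin{equation}\label{Was}
W_e(s)=C_e\,e^{b_es}\big(1+c_e\hbar+O(\hbar^2)\big),\qquad C_e\neq0,\quad\hbar\to0^+ .
\end{equation}
The numbers $c_e$ do not depend on the choice. Let $\ell_e\in H_-$ be the cycle dual to $e$.

\begin{theorem}[Uniqueness]\label{thU}
Let $(\xi,\nu)$ be admissible. Every normalized entire solution with constant term $\xi$ satisfies
\begin{equation}\label{sum}
\frac{i}{2\pi}\sum_eZ(\ell_e)\,c_e=\frac{2g-2+n}{12}+d
\end{equation}
for an integer $d\geq0$. Up to equivalence exactly one of them has $d=0$, namely the monodromy of (\ref{pencil}).
\end{theorem}

The left side of (\ref{sum}) is the counterpart of the pairing of $v$ and $v_1$ in \cite{BK}. The integer $d$ counts the lines $\{x\}\times\PP^1$ on which $\V$ jumps. Theorem \ref{thU} makes Problem \ref{RH} well posed by conditions on the monodromy only. It says nothing about solutions that are not entire.

Finally, let $Q$ vary. For a basis $\ell_i$ of $H_-$ use the coordinates $Z_i=Z(\ell_i)$ and $w_i=\log\xi(\ell_i)$, and let $v_1$ be the differential (\ref{v1}) of the pencil.

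\begin{theorem}\label{thJ}
On the admissible locus, the solutions with $d=0$ are annihilated by the commuting vector fields
\begin{equation}\label{joyce}
\frac{\p}{\p Z_i}+\frac1\hbar\frac{\p}{\p w_i}+\sum_k\Big(\frac{\p}{\p w_i}\int_{\ell_k}v_1\Big)\frac{\p}{\p w_k}.
\end{equation}
\end{theorem}

This is the kind of flat pencil of non-linear connections that Bridgeland proposed to extract from Donaldson--Thomas invariants under the name of a Joyce structure \cite{Br2}.

Several ingredients are due to others. Pencils (\ref{pencil}), parametrized by connections on the canonical cover, were used by Bridgeland \cite{Br3} to construct Joyce structures for holomorphic $Q$; for meromorphic cases see \cite{BM,DM,Zi}. The relation of shear coordinates to line bundles on $\Ch$ comes from \cite{GMN2,Ni}. The Liouville argument for Theorem \ref{thJ} follows \cite{GMN1,Br2}. The local part of Theorem \ref{thC} is in the spirit of a proposal of Kontsevich and Soibelman \cite{KS}, and Lemma \ref{jump} is a version of a theorem of Malgrange \cite{Ma}. The integer $d$ is analogous to the level of the excited states in \cite{BLZ}.

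\section{Quadratic differentials and shear coordinates}\label{secQ}

\subsection{Triangulations and cycles on the canonical cover}

The genus of $\Ch$ is $\hat g=g+g_-$, where $g_-=3g-3+n$. Let $\CC^\circ$ and $\Ch^\circ$ be the complements of the poles. Since $\pi$ is ramified, the map $\pi_*:H_1(\Ch^\circ,\Z)\to H_1(\CC^\circ,\Z)$ is onto, and its kernel is $H_-$. We identify $H^1(\Ch,\C)^-$ with the space of homomorphisms $H_-\to\C$ vanishing on all $t_j$.

The following facts can be found in \cite{BS}. The periods $Z$ are local coordinates on $\Qcal_{g,n}$. Regular directions form an open set with countable complement. For regular $\th$ the numbers $\Re(e^{-i\th}r_j)$ are non-zero; denote their signs by $\epsilon_j$. The trajectories of direction $\th$ issuing from the zeros cut $\CC^\circ$ into strips. One trajectory from each strip gives an ideal triangulation $\Sigma_\th$, with one zero in each triangle. It is unchanged under small variations of $\th$ and $Q$. Triangles may be self-folded, so we always regard them in the universal cover of $\CC^\circ$.

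On $\Ch$ we orient trajectories by $e^{-i\th}v>0$. Then $z_j^{\epsilon_j}$ is a \emph{source} and $z_j^{-\epsilon_j}$ is a \emph{sink}. An edge has two oriented lifts, over which an odd differential has the same integral, denoted by $\int_e$.

Let $p_1,\dots,p_4$ be the vertices, in counterclockwise order, of the quadrilateral with diagonal $e=p_1p_3$. Push its boundary slightly inside, orient it clockwise, and lift it so that it passes near the sources over $p_1$ and $p_3$. This is the loop $\ell_e$. The classes $\ell_e$ form a basis of $H_-$. If $z=\int v$ is the coordinate in the strip of $e$, and $z_{\rm left}$, $z_{\rm right}$ are its values at the zeros to the left and to the right of the oriented edge, then
\begin{equation}\label{Ze}
Z(\ell_e)=2(z_{\rm left}-z_{\rm right}).
\end{equation}

\subsection{Entire solutions and their Wronskians}

A \emph{framing} of a rank two local system on $\CC^\circ$ is a choice of a monodromy-invariant line near each $z_j$. Let $m_j$ be the eigenvalue of the local monodromy on this line divided by the other eigenvalue. If $m_j\neq1$, there is a second invariant line. For regular $\th$, select the given line if $\epsilon_j=+$ and the second line if $\epsilon_j=-$.

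The local system \emph{lies in the chart} $\th$ if the selected lines at the two ends of every edge of $\Sigma_\th$ are distinct. If flat sections $\psi_a$ span the selected lines at the vertices $p_a$, we put
\begin{equation}\label{cross}
Y_\th(\ell_e)=\frac{(\psi_1\wedge\psi_2)(\psi_3\wedge\psi_4)}{(\psi_2\wedge\psi_3)(\psi_1\wedge\psi_4)}
\end{equation}
and extend multiplicatively to $H_-$. We use two standard properties \cite{FG,AB}. Two local systems in the chart with equal coordinates are related by a unique projective isomorphism matching the selected lines. Also
\begin{equation}\label{cas}
Y_\th(t_j)=m_j^{-1}.
\end{equation}

Consider representations $\rho_s:\pi_1(\CC^\circ)\to GL(2,\C)$ with framings, holomorphic in $s\in\C$, such that $\det\rho_s$ is independent of $s$ and no $m_j(s)$ is constant. The second invariant lines then extend holomorphically to all $s$. Two such families are \emph{equivalent} if they differ by an entire conjugation and a character independent of $s$.

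\begin{definition}\label{entire}
Such a family is an \emph{entire solution} with constant term $\xi$ if, for every regular $\th$, it lies in the chart $\th$ for all small $\hbar\in\HH_\th$, and $X_\th=Y_\th(\rho_s)$ satisfies (R2).
\end{definition}

\begin{lemma}\label{lemcas}
An entire solution solves Problem \ref{RH}, and $m_j(s)=e^{2\pi i\lambda_j(s)}$.
\end{lemma}
\Proof The functions $X_\th(\ell)$ are meromorphic in $s\in\C$ and not identically zero, which gives (R3). They are coordinates of one local system, which gives (R1). By (\ref{cas}) and (R2), applied in three half-planes covering $\C^*$, the entire function $m_je^{-2\pi i\lambda_j}$ tends to $1$ at infinity. \QED

\begin{definition}\label{norm}
A \emph{Jost vector} at $z_j$ is a flat section $\psi_j(s)$ spanning the framing line, meromorphic in $s\in\C$ and without zeros. Its poles must be simple, and located exactly where $\lambda_j(s)$ is a negative integer and the local monodromy is not scalar. For an edge $e$ of $\Sigma_0$ joining $z_j$ to $z_k$, the \emph{Wronskian} is $W_e=\det(\psi_j,\psi_k)$, the two vectors being compared along $e$ and carried to the base point.
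\end{definition}

Jost vectors exist by the Weierstrass theorem and are unique up to entire functions without zeros. A change of paths multiplies $W_e$ by the exponential of a linear function. By Hadamard's theorem, two choices of $W_e$ of finite order differ by the exponential of a polynomial. If both satisfy (\ref{Was}), the polynomial is linear, so $c_e$ is well defined.

\section{Pencils of connections}\label{secP}

\subsection{Line bundles and admissible pairs}

We say that a logarithmic connection has \emph{exponent} $a$ when its flat sections behave as $x^a$ in a local coordinate $x$.

Given $(\xi,\nu)$, extend $\xi^{-1}$ to a character of $H_1(\Ch^\circ,\Z)$. It is the holonomy of a line bundle $F$ on $\Ch$ with a logarithmic connection, whose exponents at $z_j^+$ and $z_j^-$ we choose to differ by $\nu_j$. Any other choice differs by a pull-back from $\CC$, which does not affect projective monodromy.

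Fix a square root of the canonical bundle $K$ of $\CC$, and put $L=F\otimes\pi^*K^{-1/2}$. Let $\p$ be the connection on $L$ whose flat sections are those of $F$ multiplied by $v^{-1/2}$. It has exponent $-1/2$ at each $x_i$, and exponents $\kappa_j^\pm$ at $z_j^\pm$ with $\kappa_j^+-\kappa_j^-=\nu_j$. The loop $\ell_e$ projects to the boundary of a disc containing two zeros of $Q$, so it changes the sign of $Q^{-1/4}$. Hence
\begin{equation}\label{hol}
\operatorname{hol}_\p(\ell_e)=-\xi(\ell_e)^{-1}
\end{equation}
for every edge of every $\Sigma_\th$. Define
\[
\M=L^{-1}\otimes\mu^*L\otimes\pi^*K\otimes\Oc(z_1^-+\dots+z_n^-).
\]
Its degree is $4g-4+n=\hat g-1$. So for an admissible pair $H^0(\M)=H^1(\M)=0$.

Let $P$ be the Prym variety, that is, the image of $H^1(\Ch,\C)^-$ in the Jacobian of $\Ch$. It has dimension $g_-$.

\begin{lemma}\label{generic}
The effective bundles form a proper subvariety of the coset $\M\otimes P$. The non-admissible pairs form a nowhere dense analytic set.
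\end{lemma}
\Proof Every bundle in the coset has norm $K^2(z_1+\dots+z_n)$, and this norm has a $g_-$-dimensional space of sections. An effective divisor on $\Ch$ is determined by its image on $\CC$ up to finitely many choices. The effective bundles therefore form a subvariety of dimension less than $g_-$. When $\xi$ is replaced by $\xi e^\eta$ with $\eta\in H^1(\Ch,\C)^-$, the bundle $\M$ moves submersively in the coset. \QED

\begin{proposition}\label{dense}
Outside a countable union of proper real-analytic subsets of $\Qcal_{g,n}$, the classes $z_j^+-z_j^-$ generate a dense subgroup of $P$. For such $Q$ every $\xi$ belongs to infinitely many admissible pairs.
\end{proposition}
\Proof Take a trivalent ribbon graph of genus $g$ with $n$ faces, the $j$th of which has $k_j$ sides. Give each edge the length $2\pi$, and glue a half-infinite cylinder to each face. This produces a point $Q_0\in\Qcal_{g,n}$ at which $r_j=k_j$ and all periods of $v$ are imaginary.

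Work on the universal cover of the space of pairs $(\CC,Q)$ with a choice of the square roots $r_j$. This space is connected, being the complement of a hypersurface in an affine bundle over the product of Teichm\"uller space and $(\C^*)^n$. Let $\omega$ be the differential of the third kind on $\Ch$ with residues $\pm k_j$ at $z_j^\pm$ and imaginary periods. It is odd, and its periods are real-analytic functions of the moduli.

The point $p=\sum k_j(z_j^+-z_j^-)$ of $P$ is the unitary flat bundle with holonomy $\exp(-\int\omega)$. If its multiples are not dense in $P$, a non-trivial character of $P$ vanishes on $p$. This means that $\int_\ell\omega=2\pi im$ for some $m\in\Z$ and some $\ell\in H_-$ outside the rational span of the $t_j$.

Consider the real slice through $Q_0$ on which $r_j=k_j$ and all periods of $v$ are imaginary. There $\omega=v$, and $\int_\ell v$ is not constant, because the periods are coordinates. So each of the countably many equations defines a proper real-analytic subset.

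Adding $1$ to $\nu_j$ multiplies $\M$ by $\Oc(z_j^--z_j^+)$. The last assertion now follows from Lemma \ref{generic}. \QED

\subsection{Construction of the pencil}

Away from the $x_i$, let $E$ be the bundle on $\CC$ with $\pi^*E=L\oplus\mu^*L$, and let $\Phi=\operatorname{diag}(v,-v)$. Near $x_i$ choose coordinates with $Q=x\,dx^2$ and $x=\zeta^2$. If $l$ is a frame of $L$ and $l'=\mu^*l$, extend $E$ by the frame $e_1,e_2$ given by
\[
l=e_1+\zeta e_2,\qquad l'=e_1-\zeta e_2 .
\]
Then $\Phi e_1=xe_2\,dx$ and $\Phi e_2=e_1\,dx$, so $\Phi$ is holomorphic at $x_i$. Let $L_j\subset E_{z_j}$ be the fibre of $L$ at $z_j^+$.

For a meromorphic connection $\nabla$ on $E$, write $\nabla l=\alpha l+\beta l'$. The form $\alpha$ defines a connection on $L$, the \emph{diagonal part} of $\nabla$. The differential
\begin{equation}\label{v1}
v_1=\frac{\beta\cdot\mu^*\beta}{2v}
\end{equation}
is odd and independent of the frame. Near $x_i$ we have
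\[
\nabla e_1+\zeta\nabla e_2=(\alpha+\beta)e_1+\big(\zeta(\alpha-\beta)-d\zeta\big)e_2 .
\]
So $\nabla$ is holomorphic at $x_i$ if and only if
\begin{equation}\label{regular}
\alpha=\frac{d\zeta}{2\zeta}+O(1)\,d\zeta,\qquad\alpha+\beta=O(\zeta)\,d\zeta .
\end{equation}
In that case $\beta\cdot\mu^*\beta=(1+O(x))\,dx^2/(16x^2)$. With $z=\int_{x_i}v=\frac23x^{3/2}$, the form $zv_1$ descends to $\CC$, and
\begin{equation}\label{48}
\res_{x_i}(zv_1)=\frac1{48}.
\end{equation}

Let $J\subset\CC^\circ$ be finite. A \emph{pencil with singular set} $J$ is a family $\nabla-s\Phi$ in which $\nabla$ is a meromorphic connection with diagonal part $\p$, holomorphic on $\CC^\circ\setminus J$ and logarithmic at each $z_j$, with residue preserving $L_j$. The condition at $z_j$ says that $\beta$ is holomorphic at $z_j^+$ and has at most a simple pole at $z_j^-$. In particular $v_1$ is holomorphic at $z_j^\pm$. The exponents of the pencil at $z_j$ are
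\[
a_j^\pm=\kappa_j^\pm\pm r_js,\qquad a_j^+-a_j^-=\lambda_j .
\]

\begin{proposition}\label{unique}
For an admissible pair there is exactly one pencil with empty singular set. It depends holomorphically on $(Q,\xi,\nu)$.
\end{proposition}
\Proof The connection $\p$ satisfies the first condition in (\ref{regular}). The remaining conditions on $\beta$ can be met locally, and their local solutions form a torsor under the sheaf $\M$. Since $H^0(\M)=H^1(\M)=0$, there is a unique global solution, and it is holomorphic in parameters. \QED

This is the pencil (\ref{pencil}). We frame its monodromy by the eigenlines with eigenvalues $e^{2\pi ia_j^+}$, which extend holomorphically to all $s$. Its determinant is independent of $s$.

\section{WKB expansion and existence of solutions}

\subsection{WKB expansion of Wronskians}

Fix a regular $\th$ and a pencil with singular set $J$. At the source over $z_j$ choose a flat section $f_j=x^a(f^0+O(x))$ of $(L,\p-sv)$. Here $a=a_j^{\epsilon_j}$, and $f^0\neq0$ is independent of $s$.

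For small $\hbar$ in a closed subsector of $\HH_\th$, the number $\epsilon_j\lambda_j$ stays away from the negative real axis. So there is a unique Frobenius solution $\psi_j$ of the pencil, equal to $x^a$ times a holomorphic section, whose $L$-component is asymptotic to $f_j$ at the source. It spans the selected line.

\begin{lemma}\label{wkb}
Let $e$ be an edge of $\Sigma_\th$ joining $z_j$ to $z_k$, represented by a trajectory that avoids $J$. As $\hbar\to0$ in a closed subsector of $\HH_\th$, we have along $e$
\begin{equation}\label{wr}
\psi_j\wedge\psi_k=f_j\wedge f_k\,\Big(1+\hbar\int_ev_1+O(\hbar^2)\Big),
\end{equation}
locally uniformly in the parameters of the pencil.
\end{lemma}
\Proof Rotate $v$ and $s$ so that $\th=0$, allowing either sign $\epsilon_j$. Parametrize the lift of $e$ that leaves the source over $z_j$ by $\tau\in\R$, with $d\tau=v$. Along $\tau\leq0$ choose frames $l$ of $L$ and $l'$ of $\mu^*L$ that are holomorphic and non-zero at the source. Write
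\[
\nabla l=\alpha l+\beta l',\qquad\nabla l'=\alpha'l'+\beta'l .
\]
A section $\psi=y(l+ul')$ is flat for the pencil if and only if
\[
d\log y=sv-\alpha-u\beta',\qquad\dot u+2su=-b-cu+b'u^2,
\]
where $b=\beta/v$, $b'=\beta'/v$ and $c=(\alpha'-\alpha)/v$. These three functions and their $\tau$-derivatives are bounded. For some $\delta>0$, both $b$ and $\dot b$ are $O(e^{\delta\tau})$ if $\epsilon_j=+$, while $b'=O(e^{\delta\tau})$ if $\epsilon_j=-$. Put $h=e^{\delta\tau}$ in the first case and $h=1$ in the second. Then $b'h$ is integrable.

In the norm $\sup_{\tau\leq0}|u|/h$, the operator
\[
\mathcal Ku(\tau)=\int_{-\infty}^\tau e^{-2s(\tau-\sigma)}u(\sigma)\,d\sigma
\]
has norm at most $1/(2\Re s)=O(\hbar)$. By the contraction principle, the equation $u=\mathcal K(-b-cu+b'u^2)$ has a solution of norm $O(\hbar)$. Since $\mathcal Kb=(b-\mathcal K\dot b)/(2s)$, this solution is $u=-\hbar b/2+O(\hbar^2h)$. Integrating the equation for $y$ gives a flat section whose $L$-component is
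\[
f_j\,\exp\Big(\hbar\int_{-\infty}^\tau v_1+O(\hbar^2)\Big)
\]
and is asymptotic to $f_j$ as $\tau\to-\infty$.

This section and $\psi_j$ are both $O(|f_j|)$ at the source. For large $\Re s$, their wedge product therefore decays faster than any non-zero flat section of $\det E$. So they are proportional, and hence equal.

Apply the same argument at the other end of $e$, on the other sheet. At $\tau=0$ the product of the two functions $u$ is $O(\hbar^2)$. Since $v_1$ is odd, the two integrals add up to $\int_ev_1$. All the estimates are locally uniform in parameters. \QED

Note that $f_j\wedge f_k$, carried to a base point, is a non-zero constant times $e^{b_es}$. Here $b_e$ is a regularized integral of $v$ along $e$, and it does not depend on $\xi$.

\subsection{WKB expansion of shear coordinates}

\begin{proposition}\label{shear}
For an admissible pair, the monodromy of (\ref{pencil}) lies in the chart $\th$ for small $\hbar\in\HH_\th$, and
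\begin{equation}\label{Xas}
Y_\th(\ell)=\xi(\ell)\exp\Big(-\frac{Z(\ell)}\hbar-\hbar\int_\ell v_1+O(\hbar^2)\Big),\qquad\ell\in H_- .
\end{equation}
Both statements hold locally uniformly in $(Q,\xi,\nu)$.
\end{proposition}
\Proof The half-plane $\HH_\th$ is covered by closed subsectors of $\HH_{\th\pm\delta}$, and for small $\delta$ the three directions have the same chart. So it is enough to work in closed subsectors. There the Wronskians (\ref{wr}) do not vanish for small $\hbar$.

Insert (\ref{wr}) into (\ref{cross}). The wedge product $L\otimes\mu^*L\to\pi^*\det E$ is flat when $L$ carries the connection $\p-sv$. Continue $f_1$ along $-\ell_e$. On reaching $p_3$ it has become $cf_3$, where $c\,f_3\wedge f_2=f_1\wedge f_2$. In turn $f_3$ becomes $c'f_1$ at $p_1$, where $c'f_1\wedge f_4=f_3\wedge f_4$. The cross-ratio of the $f_a$ is thus $-cc'$, which is minus the holonomy of $\p-sv$ along $-\ell_e$. By (\ref{hol}) it equals $\xi(\ell_e)e^{-sZ(\ell_e)}$.

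The loop $-\ell_e$ runs along the sides $p_1p_2$ and $p_3p_4$ with the flow, and along the other two against it. So the four integrals of $v_1$ combine into $-\int_{\ell_e}v_1$. \QED

Theorem \ref{thE} follows from this proposition, Lemmas \ref{lemcas} and \ref{generic}, and Propositions \ref{dense} and \ref{unique}.

\section{The inverse problem}

Here we prove Theorem \ref{thC}. An object $\V$ as in the theorem has entire monodromy. By analytic continuation from $\hbar=0$, its determinant is constant and its exponents are $a_j^\pm$. The uniformity in Proposition \ref{shear} shows that it is an entire solution with constant term $\xi$.

Conversely, let $\rho_s$ be an entire solution with constant term $\xi$. We construct $\V$ first near $\hbar=0$ and then on the whole line.

\subsection{The germ at $\hbar=0$}

Let $B$ be a small ball around $0$ in $H^1(\Ch,\C)^-$. For $\eta\in B$, twist $F$ by the flat bundle with holonomy $e^{-\eta}$. This gives the pencil of the admissible pair $(\xi e^\eta,\nu)$; denote its monodromy by $\rho^\eta_s$. The exponents and the determinant of $\rho_s^\eta$ do not depend on $\eta$.

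Choose three regular directions whose half-planes cover $\C^*$. For each of them consider the map
\[
\eta\longmapsto\log\big(e^{sZ}\xi^{-1}\,Y_\th(\rho_s^\eta)\big).
\]
By (\ref{cas}) it takes values in $H^1(\Ch,\C)^-$. By (\ref{Xas}) it converges to the identity uniformly on $B$ as $\hbar\to0$ in $\HH_\th$. For small $\hbar$ it is therefore injective on $\frac12B$, and the image of $\frac12B$ contains $\frac14B$.

By (R2) and Lemma \ref{lemcas}, the vector $\log(e^{sZ}\xi^{-1}Y_\th(\rho_s))$ lies in the same space and tends to $0$. So there is a unique $\eta_\th(\hbar)\in\frac12B$ with
\[
Y_\th\big(\rho_s^{\eta_\th(\hbar)}\big)=Y_\th(\rho_s).
\]
It is holomorphic in $\hbar$ and tends to $0$. The two local systems are related by a unique projective isomorphism $T_\th(\hbar)$. This isomorphism is holomorphic in $\hbar$, because it is determined by the three lines at the vertices of one triangle.

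Let $\hbar\in\HH_\th\cap\HH_{\th'}$ be such that no $\lambda_j$ is an integer. Then $T_\th$ matches both invariant lines at every $z_j$. So the two local systems also have the same coordinates in the chart $\th'$. By uniqueness, $\eta_\th=\eta_{\th'}$ and $T_\th=T_{\th'}$, and by continuity these equalities hold on the whole overlap.

We obtain single-valued functions $\eta$ and $T$ on a punctured disc. Since $\eta\to0$, the singularity of $\eta$ at $\hbar=0$ is removable. The pencils of the pairs $(\xi e^{\eta(\hbar)},\nu)$ thus define a holomorphic bundle $\V^0$ with connection on $\CC\times\{|\hbar|<\varepsilon\}$.

\subsection{The bundle on $\CC\times\PP^1$}

Holomorphic line bundles on a punctured disc are trivial, so $T$ lifts to a holomorphic function with values in $GL(2,\C)$. It conjugates the monodromy of $\V^0$ to $\chi_\hbar\rho_s$ for some character $\chi_\hbar$. Both determinants are constant, so $\chi_\hbar^2$ is constant, and hence so is $\chi_\hbar$. Replace $\rho_s$ by $\chi\rho_s$. Its eigenvalues at $z_j$ are then $e^{2\pi ia_j^\pm}$ for large $s$, and therefore for all $s$.

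By Lemma \ref{ext}, the family $\rho_s$ extends to a holomorphic bundle $\V^\infty$ on $\CC\times\{s\in\C\}$, with a logarithmic connection of exponents $a_j^\pm$. By the uniqueness in that lemma, $T$ extends to an isomorphism of $\V^0$ and $\V^\infty$ over $0<|\hbar|<\varepsilon$. Gluing gives a holomorphic bundle $\V$ on $\CC\times\PP^1$. The bundle and its meromorphic connection are algebraic by GAGA. This proves Theorem \ref{thC}.

\section{The sum rule and uniqueness}

Let $\V$ be the bundle of an entire solution. The eigenlines of the residue with exponent $a_j^+$ form a line subbundle $\Lc_j$ of $\V|_{\{z_j\}\times\PP^1}$. Let $\delta_j$ be its degree, and let $\delta$ be the degree of $\V$ on the lines $\{x\}\times\PP^1$.

\subsection{Normalized solutions and jumping lines}

\begin{lemma}\label{deg}
If the solution is normalized, then $\delta=2\delta_j$ for all $j$.
\end{lemma}
\Proof Take a rational section of $\Lc_j$ with no zeros or poles at finite $s$. By Lemma \ref{ext} it defines a Jost vector. Measure Wronskians by a rational section of $\det\V$ of the same kind over the base point. This is allowed, since a change of volume form is the square of an entire function without zeros and can be absorbed in the Jost vectors. The chosen sections have orders $\delta_j$ and $\delta$ at $\hbar=0$. Lemma \ref{wkb}, which is uniform in $\eta$, gives
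\begin{equation}\label{Wdeg}
W_e=\hbar^{\delta_j+\delta_k-\delta}e^{b_es}\big(C_e+O(\hbar)\big),\qquad C_e\neq0 .
\end{equation}

We check that these $W_e$ have finite order. In a frame of $\V$ near $x=z_j$, $\hbar=0$, the equation reads $x\psi'=\sum_iA^{(i)}x^i\psi$, with $\|A^{(i)}\|\leq C^{i+1}|s|$. The matrix $A^{(0)}/s$ has a limit with distinct eigenvalues. So if $s$ is large and $\lambda_j$ is at distance at least $1/4$ from $\Z$, the matrices $(a_j^++m-A^{(0)})^{-1}$, $m\geq1$, are uniformly bounded. The $m$th Frobenius coefficient is then at most $(C'|s|)^m$ times the leading one.

It follows that $\log\|\psi_j\|\leq C''|s|\log|s|$ on the circle $|x|=1/(2C'|s|)$. Gronwall's inequality carries a bound of this form to the base point. The maximum principle extends it to $\psi_j\sin\pi\lambda_j$ in the excluded discs. Thus $W_e\sin\pi\lambda_j\sin\pi\lambda_k$ is entire of order at most $1$.

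Any other Wronskian of finite order differs from (\ref{Wdeg}) by the exponential of a polynomial. So (\ref{Was}) forces $\delta_j+\delta_k=\delta$ for every edge. The three such equations of a triangle give $2\delta_j=\delta$ at each of its vertices. \QED

From now on the solution is normalized. Twist $\V$ by a line bundle from $\PP^1$ so that $\delta=\delta_j=0$. On $\{z_j\}\times\PP^1$ the bundle is then an extension of $\Oc$ by $\Oc$, hence trivial, and $\Lc_j$ is constant. So $\V$ is trivial on $\{x\}\times\PP^1$ for all $x$ outside a finite set $J\subset\CC^\circ$ of \emph{jumping points}.

Over $\CC\setminus J$, evaluation at $\hbar=0$ identifies $\V$ with the pull-back of $E$. The connection is holomorphic in $s\in\C$ and has a simple pole at infinity with leading term $-s\Phi$. It therefore has the form $\nabla'-s\Phi$, with $\nabla'$ independent of $s$.

Near a point $y\in\CC^\circ$, choose a holomorphic frame of $\V$ around $(y,\hbar=0)$. In this frame the connection is
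\[
d-\big(s\Phi+A_0+\hbar A_1+\dots\big),
\]
with all coefficients holomorphic. The form $A_0$ differs from the connection form of $\nabla$ by the $\hbar$-derivative of the Higgs field of $(\xi e^{\eta(\hbar)},\nu)$. This derivative is off-diagonal, because the trace and the determinant of the Higgs field are fixed. So $d-A_0$ has diagonal part $\p$.

For $x\notin J$, the global sections of $\V$ on $\{x\}\times\PP^1$ are the columns of a matrix $G=1+\hbar G_1+\hbar^2G_2+\dots$.

\begin{lemma}\label{jump}
The coefficients of $G$ are meromorphic at $y$. The number $d_y=\res_y\tr(\Phi G_1)$ is a non-negative integer, and it vanishes if and only if $y\notin J$.
\end{lemma}
\Proof Let $\mathcal F_k$ be the bundle over a small disc around $y$ whose fibre at $x$ consists of the sections of $\V$ on $\{x\}\times\PP^1$ with a pole of order at most $k$ at $\hbar=0$. For large $k$ it is a vector bundle of rank $2k+2$. Expand its sections as $f=\sum_{i\geq-k}f_i\hbar^i$, and consider the map
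\[
\Pi:\mathcal F_k\to\C^{2k+2},\qquad f\mapsto(f_{-k},\dots,f_0).
\]
Its kernel at $x$ consists of the holomorphic sections vanishing at $\hbar=0$. This kernel is non-zero exactly when $x\in J$. The columns of $G$ are given by $\Pi^{-1}$, so they are meromorphic in $x$.

The connection maps $\mathcal F_k$ to $\mathcal F_{k+1}$, and the coefficient of $\hbar^{-k-1}$ in the image of $f$ is $-\Phi f_{-k}$. Let $\sigma$ be a holomorphic right inverse of the surjection $\mathcal F_{k+1}\to\C^2$, $f\mapsto f_{-k-1}$. Adding $\sigma(\Phi f_{-k})$ to the image of $f$ defines a holomorphic connection on $\mathcal F_k$. Its flat sections satisfy
\[
df_i=\Phi f_{i+1}+\sum_{m\geq0}A_mf_{i-m}-\sigma(\Phi f_{-k})_i,\qquad-k\leq i\leq0 .
\]
The right side depends linearly and holomorphically on $\Pi f$, except for the term $\Phi f_1$ in the equation with $i=0$. Through $\Pi^{-1}$, the vector $f_1$ is a linear function of $\Pi f$, and the coefficient of $f_0$ in it is $G_1$. Liouville's formula, applied to a flat frame, gives
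\[
d\log\det\Pi=\tr(\Phi G_1)+\text{a holomorphic form}.
\]
Hence $d_y$ is the order of vanishing of $\det\Pi$ at $y$. \QED

\subsection{Proof of the sum rule}

Write $\nabla'=d-A'$ near $y$. Comparing the terms of orders $\hbar^0$ and $\hbar^1$ in
\[
dG+G(s\Phi+A')=(s\Phi+A_0+\hbar A_1+\dots)G
\]
gives
\begin{equation}\label{gauge}
A'=A_0+[\Phi,G_1],\qquad dG_1=A_0G_1-G_1A'+A_1+[\Phi,G_2].
\end{equation}
By the first equation, $\nabla'$ is meromorphic and has diagonal part $\p$. Its residues preserve the lines $L_j$, since the $\Lc_j$ are constant. Thus $\nabla'-s\Phi$ is a pencil with singular set $J$.

Let $v_1'$ and $\tilde v_1$ be the differentials (\ref{v1}) of $\nabla'$ and of $d-A_0$. Represent the edges of $\Sigma_0$ by trajectories avoiding $J$. The Jost vectors of Lemma \ref{deg} now have constant leading coefficients, so Lemma \ref{wkb} gives
\begin{equation}\label{ce}
c_e=\int_ev_1' .
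\end{equation}

Away from the zeros of $Q$, use frames of $L$ and $\mu^*L$ that are flat for $\p$. In them $\Phi=\operatorname{diag}(v,-v)$, and both $A_0$ and $A'$ are off-diagonal. The first equation in (\ref{gauge}), followed by the upper left entry of the second, gives
\begin{align*}
v_1'-\tilde v_1&=\frac{A'_{12}A'_{21}-(A_0)_{12}(A_0)_{21}}{2v}\\
&=(G_1)_{12}A'_{21}-(A_0)_{12}(G_1)_{21}=(A_1)_{11}-d(G_1)_{11}.
\end{align*}
Taking the odd part, we get
\begin{equation}\label{diff}
v_1'=\tilde v_1+\frac{\tr(\Phi A_1)}{2v}-d\Big(\frac{\tr(\Phi G_1)}{2v}\Big).
\end{equation}

In each triangle put $z=\int_{x_i}v$, where $x_i$ is the zero it contains. Then $z/v$ is a holomorphic vector field on the triangle, and $zv_1'$ is a single-valued meromorphic form there. Multiply (\ref{diff}) by $z$ and take the residue at $y$.

The connection $d-A_0$ is holomorphic, so by (\ref{48}) the first term contributes $1/48$ if $y=x_i$, and $0$ otherwise. The second term is holomorphic. After integration by parts the third contributes $\frac12\res_y\tr(\Phi G_1)=d_y/2$. With $d=\sum_{y\in J}d_y$, the sum of all residues of $zv_1'$ in all triangles is
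\[
\frac N{48}+\frac d2 .
\]

Now integrate $zv_1'$ over the boundaries of the triangles. The vertices contribute nothing, because $v_1'$ is holomorphic there and $z$ grows only logarithmically. Each edge occurs twice, with opposite orientations. By (\ref{Ze}) and (\ref{ce}) its total contribution is
\[
\int_e\big((z-z_{\rm left})-(z-z_{\rm right})\big)v_1'=-\tfrac12Z(\ell_e)\,c_e .
\]
Hence
\[
-\frac12\sum_eZ(\ell_e)\,c_e=2\pi i\Big(\frac N{48}+\frac d2\Big),
\]
which is (\ref{sum}).

If $d=0$, then $J$ is empty by Lemma \ref{jump}, and $\nabla'=\nabla$ by Proposition \ref{unique}. Conversely, the pencil (\ref{pencil}) is normalized, by Lemma \ref{wkb} and the order estimate in the proof of Lemma \ref{deg}. It has no jumping points, so $d=0$. This proves Theorem \ref{thU}.

\subsection{Example: the hypergeometric system}

Let $g=0$ and $n=3$, and let $r_1,r_2,r_3>0$ satisfy the strict triangle inequalities. Take $E$ trivial, with three distinct lines $L_j$ and exponents $\pm\lambda_j/2$. The edges join the poles in pairs, and $Z(\ell_{12})=2\pi i(r_1+r_2-r_3)$. Up to the exponential of a linear function, Gauss's formula gives
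\[
W_{12}=\frac{\Gamma(1+\lambda_1)\,\Gamma(1+\lambda_2)}{\Gamma\big(1+\frac{\lambda_1+\lambda_2+\lambda_3}2\big)\,\Gamma\big(1+\frac{\lambda_1+\lambda_2-\lambda_3}2\big)} .
\]
The coefficient of $1/s$ in Stirling's series for $\log\Gamma(1+as+b)$ is $q(b)/(2a)$, where $q(b)=b^2+b+\frac16$. Let $\sigma$ run over the four numbers $\frac12(\nu_1+\nu_2+\nu_3)$ and $\frac12(\nu_1+\nu_2+\nu_3)-\nu_j$. The left side of (\ref{sum}) becomes
\[
\frac12\sum_\sigma q(\sigma)-\frac12\sum_jq(\nu_j)=\frac1{12},
\]
in agreement with Theorem \ref{thU}.

\section{Variation of moduli}

Here we prove Theorem \ref{thJ}. Fix an admissible point and $s_0\in\C$. Frame the monodromy at $z_j$ by the Frobenius solution of exponent $a_j^+$, unless $\lambda_j(s_0)$ is a negative integer, in which case use $a_j^-$. This framed local system is holomorphic in $(Z,w,s)$ near the chosen point. By Lemma \ref{ext}, the data $(E,L_j,\nabla-s\Phi)$ are recovered from it by a natural holomorphic construction.

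By admissibility, an off-diagonal logarithmic Higgs field on $E$ whose residues preserve the $L_j$ is zero. We use this twice.

First, the framed projective local system has no infinitesimal automorphisms. Such an automorphism gives a traceless endomorphism $u$ of $E$ preserving the $L_j$. Then $[u,\Phi]$ is a Higgs field of the kind just described, so it vanishes. Thus $u$ acts on $L$ by an odd holomorphic function, and $u=0$.

Framed $PGL(2,\C)$ representations are cut out, by the relation of the fundamental group, in the manifold of tuples of $2g$ group elements and $n$ elements with a chosen fixed point. This manifold has dimension $6g+3n$. A vector orthogonal to the image of the differential of the relation is an infinitesimal automorphism. So the relation is a submersion at our point, and a local slice for conjugation is a manifold of dimension $6g-6+3n$.

Second, for fixed $Q$ the map from $w$ to this slice is an immersion. Indeed, a tangent vector in its kernel leaves $(E,L_j,\nabla-s_0\Phi)$ unchanged to first order, up to a twist by a line bundle. The variation of $\Phi$ is then off-diagonal and preserves the $L_j$, so it vanishes. The whole pencil is unchanged to first order, and so is $w$.

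The dimensions agree, so this map is a local biholomorphism. There is therefore a unique vector field $\p_{Z_i}+\sum_kV_{ik}\p_{w_k}$ preserving the monodromy, and it is holomorphic in $s$ near $s_0$. For generic $s$ it does not depend on the choice of framing. Hence the $V_{ik}$ are entire in $s$.

The expansion (\ref{Xas}) is locally uniform, so it may be differentiated in $Z$ and $w$. Applying the vector field to it gives, in each half-plane,
\[
V_{ik}=s\,\delta_{ik}+\frac{\p}{\p w_i}\int_{\ell_k}v_1+O(\hbar).
\]
By Liouville's theorem the remainder is zero. The commutators of these fields involve only the $\p_{w_k}$ and preserve the monodromy, so they vanish. \QED

\section{Open problems}

\begin{itemize}
\item We have not counted the normalized solutions with $d>0$. They are pencils with apparent singularities. The analogy with \cite{BLZ} suggests that their numbers are the coefficients of a character of a vertex algebra.
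\item Our proof of (R3) uses the fact that all poles of $Q$ are double, so that the monodromy is holomorphic at $\hbar=\infty$. Poles of higher order need a separate analysis at that point.
\item For the exceptional differentials in Theorem \ref{thE}(b), we do not know whether every constant term occurs.
\item It remains to compare the generating function of the solution with $d=0$ with the tau-function of \cite{Br1}.
\end{itemize}

\appendix
\section{Logarithmic extensions at resonance}

Consider a holomorphic family of rank two local systems on the punctured disc $0<|x|<1$. Let the eigenvalues of the monodromy $M$ be $m^\pm=e^{2\pi ia^\pm}$, where $a^\pm$ are holomorphic in the parameters and $\lambda=a^+-a^-$ is not constant. An \emph{extension} is a holomorphic bundle over the full disc times the parameter space, extending the family, on which the connection is logarithmic with exponents $a^\pm$.

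\begin{lemma}\label{ext}
(a) There is at most one extension, and it exists where $\lambda\notin\Z$.

(b) Near a point where $\lambda=k\in\Z_{\geq0}$, a holomorphic invariant line with eigenvalue $m^+$ naturally determines an extension, together with a holomorphic eigenline of the residue of exponent $a^+$. The same holds for $k<0$, with a given line of eigenvalue $m^-$.

(c) If the parameter is $s\in\C$ and $\lambda$ is linear in $s$, the extension exists. The Jost vectors are exactly the solutions $x^{a^+}(e(s)+O(x))$ in which $e(s)$ is a holomorphic section, without zeros, of the eigenline of exponent $a^+$.
\end{lemma}
\Proof (a) Where $\lambda\notin\Z$, let $\psi^\pm$ be flat eigensections. By Frobenius' theorem every extension has the frame $x^{-a^\pm}\psi^\pm$, and this frame defines one. Two extensions thus agree outside a set of codimension two. By Hartogs' theorem they agree everywhere.

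(b) Let $\psi^+$ span the given line. Complete it to a holomorphic basis by a flat section $\chi$, so that $M\chi=m^-\chi+u\psi^+$. Put
\[
e^+=x^{-a^+}\psi^+,\qquad e'=x^{-a^-}\chi-u\,\frac{x^\lambda-x^k}{m^+-m^-}\,e^+ .
\]
For $x\neq0$ this is a frame, holomorphic also at $\lambda=k$. For $\lambda\neq k$, the section
\[
\psi^-=\chi-\frac{u}{m^+-m^-}\,\psi^+
\]
is the second eigensection, and $e'=x^{-a^-}\psi^-+\frac{u}{m^+-m^-}x^ke^+$. So the frame is single-valued, and for $\lambda\neq k$ it gives the extension of part (a). By Hartogs' theorem the connection is logarithmic at $\lambda=k$ too.

Replacing $\chi$ by $\chi+c\psi^+$ adds $cx^ke^+$ to $e'$, so the construction is natural. The eigenline of exponent $a^+$ is spanned by $e^+$ at $x=0$. For $k<0$ exchange the two signs; that eigenline is then spanned by $e'$.

(c) Over a one-dimensional base both invariant lines extend holomorphically, so (b) applies at every resonance. At $\lambda=k\geq0$, the solution with non-zero leading coefficient is $\psi^+$, which is holomorphic and non-zero. At $\lambda=k<0$ it is $\chi-u\psi^-/(m^--m^+)$, in the notation with the signs exchanged. The denominator has a simple zero. So this solution has a simple pole if $u\neq0$ at that point, that is, if $M$ is not scalar. Otherwise it is holomorphic and non-zero. \QED

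\end{document}
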